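\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\Sph}{\mathbf S}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand*\dif{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Handles and the Bernstein problem in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
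We show that an area-minimizing boundary for a smooth periodic metric on $\RR^3$ either stays within bounded distance of a plane, or has a handle of size comparable to $R$ in every large ball $B_R$. This solves the periodic Bernstein problem for surfaces of finite genus. The proof gives the same dichotomy for the perimeter defined by any strictly convex norm, with no assumption of smoothness or ellipticity.
\end{abstract}

\maketitle

\section{Introduction}
Hedlund \cite{Hed32} proved that a length-minimizing geodesic of a periodic metric on $\RR^2$ stays within bounded distance of a line. In higher dimensions, Moser \cite{Mos86} and Caffarelli and de la Llave \cite{CL01} constructed minimizing hypersurfaces within bounded distance of any given hyperplane. The periodic form of Bernstein's problem asks whether, in low dimensions, every minimizing hypersurface is of this kind. To our knowledge this is open already in $\RR^3$.

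We prove that in $\RR^3$ the only possible obstruction is topological: a counterexample must have a handle at every scale. In particular the answer is yes for surfaces of finite genus.

\subsection{Minimizers and their handles}
For a set $E\subset\RR^3$ of locally finite perimeter, with reduced boundary $\partial^*E$ and outer normal $\nu$, let
$$P(E;U):=\int_{U\cap\partial^*E}F(x,\nu)\dif\HH^2.$$
We treat two classes of integrands.
\begin{itemize}
\item[(P)] $F$ is the area integrand of a smooth $\ZZ^3$-periodic Riemannian metric.
\item[(H)] $F(x,p)=\varphi(p)$, where $\varphi$ is a norm which is \emph{strictly convex}, meaning that its unit sphere contains no segment.
\end{itemize}

\begin{definition}
A \emph{minimizer} is a set $E$ such that $P(E;B)\le P(A;B)$ whenever $B$ is a ball and $E\triangle A\Subset B$, and which is nontrivial: neither $E$ nor its complement is null. It is \emph{plane-like} if its boundary lies between two parallel planes.
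\end{definition}

We always take $E$ to be open, and write $E'$ for its exterior and $\Sigma$ for their common boundary; see Appendix \ref{appendix}.

\begin{definition}
A \emph{handle} of $E$ is a pair of closed curves $\alpha\subset E$, $\beta\subset E'$ with nonzero linking number. Its \emph{thickness} is $\dist(\alpha\cup\beta,\Sigma)$.
\end{definition}

\subsection{Periodic metrics}

\begin{mainthm}\label{thmA}
Let $E$ be a minimizer for a smooth periodic metric on $\RR^3$. Then exactly one of the following holds:
\begin{enumerate}
\item $E$ is plane-like.
\item There exists $\delta>0$ such that for every large $R$, the ball $B_R$ contains a handle of thickness at least $\delta R$.
\end{enumerate}
\end{mainthm}

\begin{corollary}\label{genus}
If $E$ is not plane-like, then $\Sigma\cap B_R$ has genus at least $c\log R$ for some $c>0$ and all large $R$. Thus every area-minimizing boundary of finite genus is plane-like.
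\end{corollary}

Theorem \ref{thmA} also applies to surfaces of infinite genus, since it is enough for the handles to have thickness $o(R)$ along one sequence of radii. For example, $E$ is plane-like as soon as one of its blow-downs is the region below a graph. We do not know whether alternative (2) ever occurs, so the problem with no topological hypothesis at all remains open.

In the work on periodic media that we know of, a minimizer is shown to be plane-like by assuming that it does not cross its integer translates \cite{Mos86,Ban89,AB06}, or that it has a periodic calibration \cite{CGN14}. Bangert \cite{Ban89} raised the related question of whether plane-like minimal graphs can cross their translates; see \cite{JV07} for its connection to De Giorgi's conjecture. We assume nothing about translates, and obtain information on them afterwards.

\begin{corollary}\label{order}
Suppose that alternative (2) fails. Then there is a unit vector $\omega$ such that $\overline E+k\subset E$ for every $k\in\ZZ^3$ with $k\cdot\omega<0$. If the coordinates of $\omega$ are rationally independent, then $\Sigma$ projects injectively to a leaf of a Lipschitz minimal lamination of $\RR^3/\ZZ^3$.
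\end{corollary}

\subsection{Strictly convex norms}
A blow-down of a minimizer of type (P) is a minimizer of type (H), where $\varphi$ is the stable norm of the metric. This norm is strictly convex, but it has a corner at every rational direction in which the torus is not foliated by minimizers \cite{AB06,CGN14}. So we need a Bernstein theorem which assumes no regularity of $\varphi$.

\begin{mainthm}\label{thmB}
Let $E$ be a minimizer for a strictly convex norm on $\RR^3$. Then either $E$ is a half-space, or alternative (2) of Theorem \ref{thmA} holds.
\end{mainthm}

For smooth uniformly convex $\varphi$, every minimizer in $\RR^3$ is a half-space, by work of Jenkins \cite{Jen61} for graphs and Almgren, Schoen, and Simon \cite{ASS77} in general. Those proofs need two-sided bounds on the Hessian of $\varphi$. De Silva and Savin \cite{DS10} proved $C^1$ regularity of Lipschitz minimizing graphs over the plane for strictly convex integrands, under restrictions on the set where the Hessian degenerates. For curves in $\RR^2$, strict convexity alone suffices \cite{Goe20}. It cannot be dropped from Theorem \ref{thmB}: an octant is a minimizer for the $\ell^1$ norm, and Taylor \cite{Tay86} lists many other crystalline cones.

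The usual monotonicity formula is not available \cite{All74}, and we replace it by a count of saddle points. Counting the pieces into which a plane cuts a saddle surface is an idea that goes back to Bernstein \cite{Ber27} and Rad\'o \cite{Rad33}. Since $\Sigma$ need not be a manifold in case (H), we formulate it with linking numbers. The key step, Proposition \ref{lens}, is that any bend in a planar section of a minimizer forces a saddle. If there are no handles, each saddle disconnects something, and this can only happen finitely often. We deduce that some blow-down is a cone, and then show that minimizing cones are flat.

\subsection{Notation and conventions}
Balls, distances, and volumes $|\cdot|$ are euclidean. For a vector $\omega$ we also write $\omega(x):=\omega\cdot x$. A \emph{tube} is a neighborhood of bounded radius of a line. Sets converge in $L^1_{\rm loc}$, and a \emph{blow-down} of $E$ is a limit of $E/R_j$ with $R_j\to\infty$. The letters $c,C$ denote positive constants which may change from line to line.

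We write $X\in\partial\varphi(n)$ to mean that $X\cdot p\le\varphi(p)$ for all $p$, with equality for $p=n$. By strict convexity, $X$ determines the direction of $n\ne0$. Since $F$ is even, every statement about $E$ also applies to $E'$.

\subsection{Outline of the paper}
\begin{itemize}
\item In \S\ref{planes} we compare minimizers with half-spaces.
\item In \S\ref{saddles} we define saddles and show how to produce them.
\item In \S\ref{cones} we classify minimizing cones. This is independent of \S\S\ref{planes}--\ref{saddles}.
\item In \S\ref{recurrence} we find a flat blow-down when alternative (2) fails.
\item In \S\ref{bounded} we treat minimizers whose handles have bounded size.
\item In \S\ref{proofs} we prove Theorems \ref{thmA} and \ref{thmB} and the corollaries.
\item Appendix \ref{appendix} states the standard results that are used throughout.
\end{itemize}

\section{Comparison with half-spaces}\label{planes}
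\subsection{The excess}
Fix a unit vector $\omega$. In case (H), let $Z$ be a constant vector in $\partial\varphi(\omega)$, and put $M_0:=0$. In case (P), let $Z$ and $M_0$ be the periodic calibration and the constant of Theorem \ref{homog}. The \emph{excess} of a set $A$ is the nonnegative measure $e_\omega(A)$ given by
$$\int\eta\dif e_\omega(A):=\int\eta\dif P(A;\cdot)-\int_AZ\cdot\nabla\eta .$$
In case (H) it equals $(\varphi(\nu)-Z\cdot\nu)\HH^2|_{\partial^*A}$, and the density vanishes only where $\nu=\omega$. Since $Z$ is divergence-free, a compactly supported change of $A$ changes $e_\omega$ and $P$ by the same amount. In both cases, for every $t$ there is a \emph{barrier at level $t$}: a set $Q$ with
$$e_\omega(Q)=0,\qquad \{\omega<t\}\subset Q\subset\{\omega<t+M_0\}.$$

\begin{lemma}\label{zero}
Any two nontrivial sets with $e_\omega=0$ are nested, and are equal if their boundaries meet. Each such set lies between $\{\omega<t\}$ and $\{\omega\le t+M_0\}$ for some $t$.
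\end{lemma}
\begin{proof}
In case (H) these sets are the half-spaces $\{\omega<t\}$. In case (P), let $e_\omega(A)=0$, so that $A$ is a minimizer. By Lemma \ref{components}, each component of $A$ has zero excess, so its blow-down is $\{\omega<0\}$. Hence $A$ is connected. The same goes for $A'$, and therefore $\partial A$ is connected. By the strong maximum principle, two nested sets of zero excess whose boundaries meet are equal.

If $A_1,A_2$ have zero excess, then so does $A_1\cap A_2$, by (\ref{submod}). This set is nontrivial, as its blow-down shows, and its boundary meets $\partial A_1$ or $\partial A_2$. So it equals $A_1$ or $A_2$. The last assertion follows by comparison with the barriers.
\end{proof}

\begin{lemma}\label{cacc}
Let $E$ be a minimizer, $Q$ a barrier, and $V$ a union of components of $E\setminus\overline Q$. For every Lipschitz $\eta\ge0$ of compact support,
$$\int\eta\dif e_\omega(Q\cup V)\le C\int_V|\nabla\eta|.$$
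\end{lemma}
\begin{proof}
Let $V_s:=V\cap\{\eta>s\}$. For almost every $s>0$, computing in a large ball,
$$P(E\setminus V_s)+P(Q\cup V_s)\le P(E)+P(Q)+C\HH^2(V\cap\{\eta=s\}).$$
Indeed, almost every point of $\partial^*V$ lies in $\partial^*E$ or in $\partial^*Q$. If it lies in just one of them, that piece of boundary is passed from one set to the other. If it lies in both, it disappears from both. Since $P(E)\le P(E\setminus V_s)$, we get
$$e_\omega(Q\cup V)(\{\eta>s\})\le P(Q\cup V_s)-P(Q)\le C\HH^2(V\cap\{\eta=s\}).$$
Now integrate in $s$.
\end{proof}

\begin{lemma}\label{tube}
Let $E$ be a minimizer and $V$ a component of $E\cap\{\omega>t\}$.
\begin{enumerate}
\item If $\sup_V\omega>t+M_0$, then $V$ is unbounded.
\item If $\sup_V\omega>t+2M_0$, then $V$ is not contained in a tube.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ be a barrier at level $t$, and apply Lemma \ref{cacc} to $V\setminus\overline Q$. If $V$ is bounded, then $Q\cup V$ has zero excess, so it equals $Q$ by Lemma \ref{zero}. This proves (1).

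In the situation of (2), apply (1) at the level $t+M_0+\delta$, with $\delta>0$ small. We find $x_j\in V$ with $|x_j|\to\infty$ and $\omega(x_j)>t+M_0+\delta$. If $V$ lies in a tube, then Lemma \ref{cacc}, with cutoffs of gradient $O(1/R)$ supported in $B_{2R}$, shows that $e_\omega(Q\cup V)$ has finite total mass. Translate by lattice vectors so that $x_j$ stays bounded. Along a subsequence, $Q$ and $Q\cup V$ converge to nontrivial sets of zero excess which agree outside a tube. By Lemma \ref{zero} the limits are equal. But $|V\cap B(x_j,\delta)|\ge c\delta^3$ by Lemma \ref{components}, and this ball misses $Q$, a contradiction.
\end{proof}

\subsection{Two Liouville lemmas}
In this subsection we are in case (H).

\begin{lemma}\label{touch}
There is no minimizer $V\subset H:=\{x_3<0\}$ such that, for some $c>0$,
\begin{equation}\label{gap}
|B(y,r)\cap H\setminus V|\ge cr^3\qquad\text{for all }y\in\partial H,\ r>0.
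\end{equation}
\end{lemma}
\begin{proof}
Let $e$ be the excess of $V$ in the direction $(0,0,1)$. If $K$ is large, there is $c'>0$ such that
$$e(B(x,Kh))\ge c'h^2\qquad\text{whenever }x\in V,\ x_3>-h.$$
Otherwise, scaling to $h=1$ and passing to a limit, we would obtain a set satisfying (\ref{gap}) which agrees in $B(x,K)$ with a horizontal half-space of height at least $-1$. This is impossible for large $K$.

Let $v(h,R):=|V\cap\{x_3>-h\}\cap B_R|$. Cover this set by balls of radius $h$ with bounded overlap. The last estimate and Lemma \ref{cacc} give, for $R\ge Kh$,
$$v(h,R)\le Ch\,e\big(B_{2R}\cap\{x_3>-(K+1)h\}\big)\le\frac{Ch}{R}\,v((K+1)h,4R).$$
Use this three times, and then the trivial bound $v(h,R)\le ChR^2$. We get $v(h,R)\le Ch^4/R$ for large $R$. So $V$ is empty.
\end{proof}

\begin{lemma}\label{slab}
A plane-like minimizer is a half-space.
\end{lemma}
\begin{proof}
By the density estimates we may assume $\{\omega<-1\}\subset E\subset\{\omega<1\}$. Fix a unit vector $k$ with $k\cdot\omega>0$. Let $\pi$ be the orthogonal projection along $k$, and $T_\rho:=\{|\pi|<\rho\}$. Let $E^*$ be the set which meets each line $\ell$ parallel to $k$ in a half-line, chosen so that $\int_\ell(1_E-1_{E^*})=0$.

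The vector measures $\nu\HH^2$ on $\partial^*E$ and on $\partial^*E^*$ have the same pushforward under $\pi$. Write it as $n\mu$, with $|n|=1$. Since $E^*$ is the subgraph of a $BV_{\rm loc}$ function, $n\cdot k\ge0$ and $P(E^*;T_\rho)=\int_{\pi(T_\rho)}\varphi(n)\dif\mu$. Choose $X\in\partial\varphi(n)$ measurably. By strict convexity, for each $\delta>0$,
$$P(E;T_\rho)-P(E^*;T_\rho)=\int_{T_\rho\cap\partial^*E}\big(\varphi(\nu)-(X\circ\pi)\cdot\nu\big)\dif\HH^2\ge c_\delta\HH^2(T_\rho\cap\{\nu\cdot k<-\delta\}).$$
By minimality, the left side is at most $C\HH^2((E\triangle E^*)\cap\partial T_\rho)$ for almost every $\rho$. Almost every line on which $E$ and $E^*$ differ meets $\partial^*E$ at a point where $\nu\cdot k<0$. Averaging over $\rho\in(R,2R)$, we find
$$\HH^2(T_R\cap\{\nu\cdot k<-\delta\})\le\frac CR\,\HH^2(T_{2R}\cap\{\nu\cdot k\le0\}).$$

Let $a(K,R):=\HH^2(B_R\cap\{\nu\in K\})$. A compact set $K\subset\Sph^2\setminus\{\omega\}$ is covered by finitely many caps $\{\nu\cdot k<-\delta\}$ as above. So there is another compact set $K'\subset\Sph^2\setminus\{\omega\}$ with $a(K,R)\le CR^{-1}a(K',CR)$ for $R\ge1$. Three such steps and the area bound $CR^2$ give $a(K,R)\le C/R$. Hence $\nu=\omega$ almost everywhere.
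\end{proof}

\section{Saddles and lenses}\label{saddles}
\subsection{Saddles}
For a path $\gamma$, let $\hat\gamma$ be the closed curve formed by $\gamma$ and the segment joining its endpoints.

\begin{definition}
A minimizer is \emph{$M$-unlinked} if it has no handle $(\alpha,\beta)$ with $\dist(\alpha,\beta)>M$. It is \emph{unlinked} if it has no handle at all.
\end{definition}

Handles of a limit persist in the approximating sets. So a limit of unlinked minimizers is unlinked, as is any limit of $(E-x_j)/r_j$ with $r_j\to\infty$ and $E$ $M$-unlinked.

\begin{definition}
Let $\omega$ be a unit vector. A \emph{saddle} in the direction $\omega$ is a pair of paths $\alpha\subset E$, $\beta\subset E'$ such that:
\begin{enumerate}
\item $\omega-\max_\beta\omega>0$ at both endpoints of $\alpha$.
\item $\min_\alpha\omega-\omega>0$ at both endpoints of $\beta$.
\item $\lk(\hat\alpha,\hat\beta)\neq0$.
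\end{enumerate}
Its \emph{margin} is the least of $\dist(\alpha,\beta)$ and the four numbers in (1) and (2). Its \emph{level interval} is $[\min_\alpha\omega,\max_\beta\omega]$.
\end{definition}

Conditions (1) and (2) make $\hat\alpha$ and $\hat\beta$ disjoint. By (3), no plane separates them, so the level interval is nonempty. A saddle remains a saddle for all nearby directions.

\begin{lemma}\label{split}
Suppose that $E$ is $M$-unlinked and that $(\alpha,\beta)$ is a saddle of margin greater than $M$. Then either the endpoints of $\alpha$ lie in different components of $E\cap\{\omega>\max_\beta\omega+M\}$, or the endpoints of $\beta$ lie in different components of $E'\cap\{\omega<\min_\alpha\omega-M\}$.
\end{lemma}
\begin{proof}
Otherwise, close up $\alpha$ and $\beta$ by paths in these two sets. The resulting curves are more than $M$ apart. Each added path is homotopic to the corresponding segment within its half-space, so the linking number is $\lk(\hat\alpha,\hat\beta)\neq0$.
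\end{proof}

\subsection{Lenses}
Fix $\eps:=1/100$.

\begin{definition}
Let $D>0$ and $0<\theta\le1$. A \emph{$(D,\theta)$-lens} consists of a point $b\in E'$, orthonormal coordinates centered at $b$, and a path $\alpha\subset E\cap\{x_2=0\}$, such that:
\begin{enumerate}
\item $x_3>-\eps D$ on $\alpha$, and $x_3>D$ at the endpoints of $\alpha$.
\item $\hat\alpha$ has nonzero winding number about $b$ in the plane $\{x_2=0\}$.
\item $b$ and $\alpha$ are at distance at least $\theta D$ from $\Sigma$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{lens}
Suppose that a minimizer has a $(D,\theta)$-lens with $\eps\theta D>4M_0$, and let $\sigma>0$ be small enough. Then it has a saddle $(\alpha,\beta)$ of margin at least $\eps\theta D/2$. The direction of the saddle is that of a linear form $\ell=x_3\pm\sigma x_1+tx_2$, and $\min_\alpha\ell>-D/2$, $\max_\beta\ell<D/2$.
\end{proposition}
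\begin{proof}
Take $\sigma\le1$ with $\sigma|x_1|<\eps D$ on $\alpha$. Fix the sign $\pm$, and for $|t|\le1/\theta$ let $\ell_t:=x_3\pm\sigma x_1+tx_2$. Then $|\nabla\ell_t|\le2/\theta$, and $\ell_t>-2\eps D$ on $\hat\alpha$, and $\ell_t>(1-\eps)D$ on the segment which closes $\alpha$.

Call a path a \emph{descent} for $t$ if it starts at $b$, stays in $E'\cap\{\ell_t<D/2\}$, and ends in $\{\ell_t<-3\eps D\}$. Prolong a descent by a segment to the point $o:=(0,0,-D)$. The result is a path from $b$ to $o$ which misses $\hat\alpha$. Say that two descents are \emph{equivalent} if their prolongations form a loop whose linking number with $\hat\alpha$ is zero. If some $t$ has two inequivalent descents, then joining them at $b$ gives a path $\beta$ such that $(\alpha,\beta)$ is the required saddle. Suppose that this never happens, for either sign.

A descent for $t$ is also a descent for all nearby $t$. So if every $t$ had a descent, all descents would be equivalent. But the segments from $b$ to $(0,-\theta D/2,0)$ and to $(0,\theta D/2,0)$ are descents for $t=1/\theta$ and $t=-1/\theta$ respectively. The loop they determine crosses $\{x_2=0\}$ only at $b$ and $o$, and $\hat\alpha$ winds about $b$ but not about $o$. So they are inequivalent, and some $t$ has no descent.

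Doing this for both signs gives independent linear forms $\ell_+,\ell_-$ such that
\begin{equation}\label{floor}
\ell_\pm\ge-3\eps D\quad\text{on the component of }E'\cap\{\ell_\pm<D/2\}\text{ which contains }b.
\end{equation}
Let $\bar\ell:=(\ell_++\ell_-)/2$, and let $V$ be the component of $E'\cap\{\bar\ell<\eps D\}$ which contains $b$. Follow a path in $V$ from $b$. As long as both $\ell_\pm<D/2$, (\ref{floor}) gives $\ell_\pm=2\bar\ell-\ell_\mp<5\eps D$. Hence neither form ever reaches $D/2$, and
$$V\subset\{-3\eps D\le\ell_+\le5\eps D\}\cap\{-3\eps D\le\ell_-\le5\eps D\}.$$
So $V$ lies in a tube. The distance from $b$ to the plane $\{\bar\ell=\eps D\}$ is at least $\eps\theta D/2>2M_0$, which contradicts Lemma \ref{tube}(2) for $E'$.
\end{proof}

\begin{lemma}\label{convex}
Let $E$ be a minimizer of type (H). Let $U$ be a relatively open convex subset of a plane $\Pi$, and suppose that some component of $E\cap U$ is not convex. Then $E$ has a saddle. If $0\in\Pi\setminus U$, it has a saddle whose level interval does not contain $0$.
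\end{lemma}
\begin{proof}
Trying to shorten polygonal paths, we find a triangle $T\subset U$ with two sides in $E$, and third side not contained in $E$. Lengthen the first two sides slightly, so that $T\setminus E$ meets the interior of $T$. For the first assertion we are free to move the origin, so in either case assume $0\in\Pi\setminus T$.

Let $z$ be a unit linear form on $\Pi$ which is nearly constant on the third side and smaller at the opposite vertex. Then $m:=\min_{T\setminus E}z$ is less than every value of $z$ on the third side, and is attained at an interior point $x_*$ of $T$. We can arrange that $m\neq0$: if $m=0$, perturb $z$ so that $z(x_*)<0$.

Let $D>0$ be much smaller than $|m|$ and small enough for the following path $\alpha$ to exist. It goes down the first side from $z=m+2D$ to $z=m-\eps D/2$, crosses $T$ at that level, and goes up the second side to $z=m+2D$. Then $\alpha\subset E$, and $\hat\alpha$ winds about $x_*\in\overline{E'}$. Choose $b\in E'$ close to $x_*$, and rotate $\Pi$ and $\alpha$ slightly about the origin so that the plane contains $b$. This is a $(D,\theta)$-lens for some $\theta>0$. In its coordinates the original origin has $x_2=0$ and $|x_3|>D$. Apply Proposition \ref{lens} with $\sigma$ small.
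\end{proof}

\section{Minimizing cones}\label{cones}

\begin{proposition}\label{cone}
A minimizer of type (H) which is a cone is a half-space.
\end{proposition}

\subsection{The first variation}
The boundary of $E$ also minimizes $\varphi$-area among integral currents. Indeed, a competitor is the boundary of $1_E+f$, with $f$ an integer-valued $BV$ function of compact support, and by the coarea formula the set $\{1_E+f\ge1\}$ does at least as well.

The boundary of $E\cap\Sph^2$ is a countable sum of simple closed Lipschitz curves, with no cancellation \cite[4.2.25]{Fed69}. Therefore the cone over any subfamily of these curves is minimizing. Let $\gamma(s)$ be one of them, parametrized by arclength, and let $n:=\gamma\times\gamma'$. Then $\Phi(r,s):=r\gamma(s)$ minimizes $\iint\varphi(\Phi_r\times\Phi_s)\dif r\dif s$ under compactly supported Lipschitz perturbations.

Perturb $\Phi$ in the direction $r^{-1}\chi(\log r)\zeta(s)$, where $\chi$ is a cutoff function and $\zeta$ is a Lipschitz vector field along $\gamma$. The first-order change of $\Phi_r\times\Phi_s=rn$ is
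$$r^{-1}\big[\chi\,(\gamma\times\zeta)'+\chi'\,\zeta\times\gamma'\big].$$
Let $\varphi'(n;\cdot)$ be the one-sided directional derivative, which is sublinear. Taking $\chi=1$ on longer and longer intervals, with $\chi'$ bounded and supported on two unit intervals, we obtain
$$\int\varphi'\big(n;(\gamma\times\zeta)'\big)\dif s\ge0\qquad\text{for all }\zeta.$$
By the Hahn--Banach theorem in $L^1$, there is $X\in L^\infty$ with $X(s)\in\partial\varphi(n(s))$ almost everywhere and $\int X\cdot(\gamma\times\zeta)'\dif s=0$ for all $\zeta$. In other words, $X\times\gamma$ is Lipschitz and
\begin{equation}\label{EL}
(X\times\gamma)'=X\times\gamma'.
\end{equation}

It follows that $\gamma$ is $C^1$. To see this, discard a null set of parameters, and let $(X_*,n_*)$ be a limit point of $(X(s),n(s))$ as $s\to s_0$. Then $X_*\in\partial\varphi(n_*)$ and $n_*\perp\gamma(s_0)$. By continuity of $X\times\gamma$, the restriction of $X_*$ to the plane $\gamma(s_0)^\perp$ does not depend on the limit point. By strict convexity, neither does $n_*$.

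\subsection{Proof of Proposition \ref{cone}}
In suitable orthonormal coordinates, $\gamma$ is locally a positive multiple of $\Gamma(t)=(t,u(t),1)$, where $f:=u'$ is continuous. The normal is a positive multiple of
$$N:=\Gamma\times\Gamma'=(-f,1,tf-u).$$
Equation (\ref{EL}) also holds with $\Gamma$ in place of $\gamma$. Write $X=(X_1,X_2,\psi)$. The first two components of (\ref{EL}) say that $A:=X_1-t\psi$ and $B:=X_2-u\psi$ are Lipschitz, with $A'=-\psi$ and $B'=-\psi f$. Moreover $\varphi(N)=X\cdot N=B-fA$ almost everywhere, so $\varphi(N)=B-fA$ everywhere. Therefore, for almost every $\tau$ and every $b$,
\begin{equation}\label{bregman}
0\le\varphi(N(b))-X(\tau)\cdot N(b)=\int_\tau^b\big(\psi(t)-\psi(\tau)\big)\big(f(b)-f(t)\big)\dif t.
\end{equation}

Suppose that $f$ is not constant. Choose $a<b$ such that $f(a)\neq f(b)$ and $f$ stays between these two values on $[a,b]$. If $f(a)<f(b)$, choose $\tau_j\in(a,b)$ such that $\psi(\tau_j)$ tends to the essential supremum of $\psi$ on $(a,b)$. If $f(a)>f(b)$, use the essential infimum. For $\tau=\tau_j$ the right side of (\ref{bregman}) is at most $o(1)$, and the same is true with $a$ in place of $b$. So a limit point of $X(\tau_j)$ lies in $\partial\varphi(N(a))\cap\partial\varphi(N(b))$, which contradicts strict convexity.

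Thus, for any minimizing cone, each of the curves $\gamma$ is a great circle. Suppose that there are two of them. They are distinct, because the boundary of a set has multiplicity one. The cone over their sum is minimizing, and is the sum without cancellation of the boundaries of $H_1\cap H_2$ and $H_1\cup H_2$, where $H_1,H_2$ are transverse half-spaces. So the wedge $H_1\cap H_2$ is a minimizing cone. Its boundary meets $\Sph^2$ in a simple closed curve which is not a great circle, a contradiction. \qed

\section{Finding a flat blow-down}\label{recurrence}
Call a minimizer $E$ of type (H) \emph{recurrent} if $0\in\Sigma$ and $E/\lambda_j\to E$ for some sequence $\lambda_j\to0$. In the next two lemmas, $E$ is recurrent and unlinked.

\subsection{Counting saddles}

\begin{lemma}\label{count}
The level interval of every saddle of $E$ contains $0$.
\end{lemma}
\begin{proof}
Let $(\alpha,\beta)$ be a saddle in the direction $\omega$ whose level interval $I$ misses $0$. After perturbing $\omega$, we can choose $\rho\in(1/2,1)$ such that the circle $\mathcal C:=\{\omega=0\}\cap\partial B_\rho$ meets $\Sigma$ only at points of $\partial^*E$, and at these points is not orthogonal to $\nu$. This follows from the area formula on $\Sigma$, applied to the map whose components are $|x|$ and the angle about a generic line through $0$.

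By recurrence, $(\lambda_j\alpha,\lambda_j\beta)$ is a saddle of $E$ for all large $j$. Apply Lemma \ref{split}, pass to a subsequence, and replace $(E,\omega)$ by $(E',-\omega)$ if necessary. We may then assume that the endpoints of $\lambda_j\alpha$ lie in different components of $E\cap\{\omega>t_j\}$, where $t_j:=\lambda_j\max_\beta\omega$. Let $V_j$ be either of these components. We claim that along a subsequence,
\begin{equation}\label{fat}
|V_j\cap B_2|\ge c>0.
\end{equation}

By Lemma \ref{tube}(1), there is $x_j\in V_j\cap\partial B_\rho$ with $\tau_j:=\omega(x_j)-t_j\ge c\lambda_j$. Thus $|\omega(x_j)|\le C\tau_j$. By Lemma \ref{components},
\begin{equation}\label{small}
|V_j\cap B(x_j,r)|\ge cr^3\qquad\text{for }r\le\tau_j.
\end{equation}
This proves (\ref{fat}) unless $\tau_j\to0$, in which case we may assume $x_j\to x\in\mathcal C$. If $x\in E$, then (\ref{fat}) is clear. Otherwise $x\in\partial^*E$, and for each $\kappa>0$ there is $r>0$ such that $E$ contains the convex set
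$$K_\kappa:=\{y\in B(x,r):(y-x)\cdot\nu(x)<-\kappa|y-x|\}.$$
For small $\kappa$, the set $V_j$ meets $K_\kappa$ along a subsequence. If $|x_j-x|/\tau_j$ is bounded, this follows from (\ref{small}), because $E\setminus K_\kappa$ has density $O(\kappa)$ at $x$. If $|x_j-x|/\tau_j\to\infty$, then $(x_j-x)/|x_j-x|$ tends to a tangent vector of $\mathcal C$, which is not orthogonal to $\nu(x)$; since $x_j\in E$, it follows that $x_j\in K_\kappa$. Hence $V_j$ contains the convex set $K_\kappa\cap\{\omega>t_j\}$. As $\nu(x)\neq\pm\omega$, this has volume bounded below when $\kappa$ is small, and (\ref{fat}) follows.

Choose finitely many closed balls in $E\cap\{\omega>0\}$ which cover all but a small part of the volume of $E\cap\{\omega>0\}\cap B_2$. Let $S$ be the set of their centers. By (\ref{fat}), for large $j$ both components contain a point of $S$. For $|t|$ small, let $n(t)$ be the number of components of $E\cap\{\omega>t\}$ which meet $S$. Then $n$ is nondecreasing and bounded. It increases strictly across each interval $\lambda_jI$, since below this interval the two components are joined by $\lambda_j\alpha$. But $0\notin I$, so infinitely many of these intervals are disjoint, a contradiction.
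\end{proof}

\subsection{Recurrent minimizers are flat}

\begin{lemma}\label{rays}
Each ray from the origin meets $E$ in finitely many intervals.
\end{lemma}
\begin{proof}
Let $U$ be an open half-plane bounded by a line through $0$. By Lemmas \ref{convex} and \ref{count},
\begin{equation}\label{sections}
\text{the components of $E\cap U$ and of $E'\cap U$ are convex.}
\end{equation}
For $x\in E$, let
$$G(x):=\sup\{t\ge1:x/s\in E\text{ for all }s\in[1,t]\}\in(1,\infty].$$
This function is concave on each ball contained in $E$. Indeed, let $x,y$ lie in such a ball, $1\le s<G(x)$, $1\le t<G(y)$, and $0\le a\le1$. Then $x,y,x/s,y/t$ lie in one component as in (\ref{sections}), and the point $(ax+(1-a)y)/(as+(1-a)t)$ is a convex combination of $x/s$ and $y/t$. It follows that on each component of $E$, either $G\equiv\infty$ or $G$ is finite.

We claim that $G$ is locally linear where it is finite. Suppose that $G(x)<\infty$, and extend $G$ homogeneously, from a small ball about $x$ to the cone over that ball. Let $W$ be a small ball about $x_0:=x/G(x)$. The convex set $K:=W\cap\{G>1\}$ lies in $E$, and its boundary in $W$ misses $E$. So $K$ is a component of $E\cap W$, and minimizes in $W$. By Proposition \ref{cone}, its tangent cone at $x_0$ is a half-space.

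Suppose that $x_0$ is in the closure of $V:=(E\cap W)\setminus K$. By Lemma \ref{components}, a blow-up of $V$ at $x_0$ is a minimizer contained in the opposite half-space. It satisfies (\ref{gap}), by the density estimate for $E'$ at points of $\partial K$. This contradicts Lemma \ref{touch}. Therefore $E=\{G>1\}$ and $E'=\{G<1\}$ near $x_0$. By (\ref{sections}), the second set is also convex near $x_0$. So $\{G=1\}$ is planar there, which proves the claim.

Thus on each component of $E$, either $G\equiv\infty$ or $G$ is a single linear form. The inner endpoint of the radial interval through $x$ is $x/G(x)$, so each ray meets each component in at most one interval. By Lemma \ref{components}, there are finitely many components.
\end{proof}

\begin{proposition}\label{blowdown}
Let $E$ be a minimizer of either type for which alternative (2) of Theorem \ref{thmA} fails. Then some blow-down of $E$ is a half-space.
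\end{proposition}
\begin{proof}
There are $R_j\to\infty$ such that the handles in $B_{R_j}$ have thickness $o(R_j)$. So some blow-down $A_0$ has no handle in $B_1$. Any limit of $2^kA_0$ as $k\to\infty$ is an unlinked blow-down of $E$. The unlinked blow-downs thus form a nonempty compact metrizable space, invariant under $A\mapsto2A$. By Birkhoff's recurrence theorem, one of them, $A$, is recurrent.

If $A$ is not a cone, there are $x\in A$ and $\mu>0$ with $\mu x\in A'$. By recurrence, $\lambda_jx\in A$ and $\lambda_j\mu x\in A'$ for all large $j$, contrary to Lemma \ref{rays}. So $A$ is a cone, and Proposition \ref{cone} applies.
\end{proof}

\section{Minimizers with bounded handles}\label{bounded}
\subsection{Ruling out saddles}

\begin{lemma}\label{nosaddle}
There is $C_0$, depending only on $F$, such that an $M$-unlinked minimizer of either type has no saddle of margin greater than $M+C_0M_0$.
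\end{lemma}
\begin{proof}
By Proposition \ref{blowdown}, $E/R_j\to\{\xi<0\}$ for a unit vector $\xi$ and some $R_j\to\infty$. Let $e:=e_\xi(E)$. The energies converge, so we can choose $\eps_j\to0$ such that $e(B_{3R_j})=o(\eps_jR_j^2)$.

Suppose that $(\alpha,\beta)$ is a saddle of margin greater than $M+C_0M_0$. Then there are $\tau_0>(C_0-1)M_0$ and an open set $U\subset\Sph^2$ such that it is a saddle of margin greater than $M+M_0+\tau_0$ for every $\omega\in U$. Shrinking $U$, we find a unit vector $w$ with $w\cdot\xi<0$ and $w\cdot\omega\ge c>0$ on $U$. Choose $\Lambda$ so that the levels $t$ which occur in Lemma \ref{split} satisfy $|t|\le(\Lambda-1)\tau_0$.

\emph{Choice of direction and radius.} Call $B(x,r)$ \emph{bad} if $|x|\le2R_j$, $\tau_0\le r\le R_j$, and $e(B(x,r))>\eps_jr^2$. By the Vitali covering lemma, there are disjoint bad balls $B(y_i,r_i)$ such that each bad ball $B(x,r)$ meets one of them with $r\le2r_i$. They satisfy $\sum r_i^2=o(R_j^2)$. Consider the pairs $(\omega,\rho)\in U\times(R_j,2R_j)$ for which some bad ball has $|x|=\rho$ and $|\omega(x)|\le\Lambda r$. They form a set of measure at most $C\sum r_i^2/R_j=o(R_j)$. For large $j$, fix a pair $(\omega,\rho)$ outside this set.

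By Lemma \ref{split} and symmetry, we may assume that the endpoints of $\alpha$ lie in different components of $E\cap\{\omega>t\}$. Let $V$ be either one. We shall show that
\begin{equation}\label{big}
|V\cap B_{3R_j}|\ge cR_j^3,
\end{equation}
with $c$ independent of $j$. This is a contradiction, since for small $\delta$ and large $j$ both components would then meet the convex set $\{\xi<-\delta R_j\}\cap\{\omega>\delta R_j\}\cap B_{3R_j}$, which is contained in $E$.

\emph{Proof of (\ref{big}).} By Lemma \ref{tube}(1) there is $x\in V\cap\partial B_\rho$ with $\tau:=\omega(x)-t\ge\tau_0$. Then $|\omega(x)|\le\Lambda\tau$, so
$$e(B(x,r))\le\eps_jr^2\qquad\text{for }\tau\le r\le R_j.$$
Fix $\delta>0$. For large $j$ and every such $r$, there is $s\in\RR$ such that
\begin{equation}\label{sandwich}
\{\xi<s\}\subset E\subset\{\xi<s+M_0+\delta r\}\qquad\text{within }B(x,r/2).
\end{equation}
This follows by compactness. Along a sequence with $r\to\infty$, the rescaled sets converge to a set of zero excess in the unit ball, which has constant normal there. Along a sequence with $r$ bounded, lattice translates converge to a set of zero excess in all of $\RR^3$, and this set is either trivial or described by Lemma \ref{zero}.

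Let $K$ be large depending on $w\cdot\xi$, and $\delta$ small depending on $K$. If $K\tau>R_j$, then Lemma \ref{components} gives (\ref{big}). Otherwise use (\ref{sandwich}) with $r=K\tau$. If $C_0$ is large, the slab there is thin compared to $\tau$, whereas $|V\cap B(x,\tau)|\ge c\tau^3$. So there is $y\in V\cap B(x,\tau)$ with $\xi(y)<s$. Then $y+aw\in E$ for $0\le a\le K\tau/4$.

For $K\tau/4\le a\le R_j/4$, use (\ref{sandwich}) with $r=4a$. Since $x\in E$, we have $s>\xi(x)-M_0-4\delta a$, while $\xi(y+aw)\le\xi(x)+\tau-a|w\cdot\xi|$. So $E\cap\{\omega>t\}$ contains a ball of radius $ca$ about $y+aw$. All these balls lie in $V$, and the last one gives (\ref{big}).
\end{proof}

\begin{proposition}\label{unlinked}
An unlinked minimizer of type (H) is a half-space.
\end{proposition}
\begin{proof}
By Lemmas \ref{nosaddle} and \ref{convex}, every component of every planar section of $E$ or $E'$ is convex. Shortening polygonal paths one vertex at a time, we see that the components of $E$ and $E'$ are themselves convex. Each is a minimizer, so its asymptotic cone is a half-space by Proposition \ref{cone}. Hence each is a half-space. They are disjoint, so $E$ and $E'$ have one component each.
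\end{proof}

\subsection{Bounding the width}

\begin{proposition}\label{planelike}
An $M$-unlinked minimizer of either type is plane-like.
\end{proposition}
\begin{proof}
Assume $0\in\Sigma$. By Proposition \ref{unlinked},
\begin{equation}\label{allflat}
\text{every limit of $(E-x_j)/r_j$, with $x_j\in\Sigma$ and $r_j\to\infty$, is a half-space.}
\end{equation}
Let $w(r)$ be the least width of a slab containing $\Sigma\cap B_r$. Then $w(r)=o(r)$, and we must show that $w$ is bounded. Suppose not. Since $w$ is sublinear, there is a sequence $r\to\infty$ along which $w(4r)\le4w(r)$. Write $w:=w(r)$, so $w\to\infty$.

Choose coordinates, depending on $r$, in which $\Sigma\cap B_{4r}\subset\{|x_3|\le4w\}$, with $E$ below and $E'$ above. By (\ref{allflat}), any limit of $(E-x)/w$ with $x\in\Sigma\cap B_{3r}$ is a half-space, and its boundary lies in a horizontal slab. Consequently,
\begin{equation}\label{osc}
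\text{points of $\Sigma\cap B_{3r}$ at horizontal distance at most $w$ have heights differing by $o(w)$.}
\end{equation}
For each point $x'$ of the closed horizontal disk of radius $2r$, let $u(x')$ be the height of some point of $\Sigma\cap B_{3r}$ over $x'$.

On some segment in this disk, $u$ differs from the affine interpolant of its endpoint values by more than $w/5$. Otherwise, consider an inscribed equilateral triangle. Every point of it lies on a segment from a vertex to the opposite side, so $u$ would be within $2w/5$ of an affine function on the triangle. The triangle contains the disk of radius $r$, so we would have $w(r)\le4w/5+o(w)$, which is absurd.

Exchanging $E$ and $E'$ if necessary, let $2D\in(w/5,8w]$ be the supremum of the amount by which $u$ lies below its chord on this segment. By (\ref{osc}), the length of the segment divided by $w$ tends to infinity, so the slope of the chord tends to $0$. Sample $u$ at points of the segment which are at most $w/2$ apart, including the endpoints. Let $\alpha$ be the polygonal interpolant, lowered by $\eps D/5$. Let $b$ lie at height $\eps D/5$ above a point of the graph of $u$ where the supremum is attained up to $o(w)$.

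By (\ref{osc}), $\alpha\subset E$ and $b\in E'$, and both are at distance at least $\eps D/10$ from $\Sigma$. If we measure height orthogonally to the chord, they form a $(D,\eps/10)$-lens. As $D\to\infty$, Proposition \ref{lens} gives saddles of arbitrarily large margin, contrary to Lemma \ref{nosaddle}.
\end{proof}

\section{Proofs of the main results}\label{proofs}
\subsection{Flatness at large scales}
For $x\in\Sigma$, say that $E$ is \emph{$\delta$-flat in $B(x,r)$} if there is a unit vector $n$ such that, within this ball, $E$ contains $\{y:(y-x)\cdot n<-\delta r\}$ and $E'$ contains $\{y:(y-x)\cdot n>\delta r\}$.

\begin{lemma}\label{reif}
There is an absolute constant $\delta_0>0$ such that if $E$ is $2\delta_0$-flat in $B(x,r)$ for all $x\in\Sigma$ and $r\ge L$, then $E$ is $8L$-unlinked.
\end{lemma}
\begin{proof}
Scale so that $L=1$. Let $d$ be the signed distance to $\Sigma$, positive in $E'$, and let $\rho:=\max(1,|d|)$. For $y\in\RR^3$, let $n(y)$ be a direction of flatness in the ball of radius $100\rho(y)$ about a nearest point of $\Sigma$. On $B(y,\rho(y))$, the function $d$ is within $C\delta_0\rho(y)$ of an affine function with gradient $n(y)$. In particular $n$ oscillates by at most $C\delta_0$ on $B(y,\rho(y)/2)$. A partition of unity gives a smooth vector field of length at most $1$ which is within $C\delta_0$ of $n(y)$ on $B(y,\rho(y)/4)$, for every $y$. Let $\Psi_t$ be its flow.

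For $0\le t\le\rho(y)/4$ we have $d(\Psi_ty)\ge d(y)+t-C\delta_0\rho(y)$. Iterating, if $\delta_0$ is small then $d(\Psi_ty)\ge t/3-1$ for all $y\in E'$ and $t\ge0$. Likewise $d(\Psi_{-t}y)\le1-t/3$ for $y\in E$.

Let $\alpha\subset E$ and $\beta\subset E'$ be closed curves more than $8$ apart. The curves $\Psi_{-t}\alpha$ and $\Psi_t\beta$ are disjoint: for $t\le4$ because they move at speed at most $1$, and for $t>3$ because they lie on opposite sides of $\Sigma$. Fix $x\in\Sigma$. For large $t$, both curves lie in $B(x,2t)$, at distance at least $t/4$ from $\Sigma$. By flatness in $B(x,4t)$, a plane separates them. Hence $\lk(\alpha,\beta)=0$.
\end{proof}

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}
Suppose that $\Sigma$ lies in a slab. By the density estimates, $E$ and $E'$ each contain one of the two remaining half-spaces. So no handle is thicker than the slab, and the alternatives exclude each other.

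Now suppose that alternative (2) fails. By Proposition \ref{blowdown}, $E/R_j$ converges to a half-space for some $R_j\to\infty$. Call a pair $(x,r)$, with $x\in\Sigma$, \emph{rough} if $E$ is not $\delta_0$-flat in $B(x,r)$. There are $\kappa_j\to0$ such that every rough pair with $|x|,r\le R_j$ has $r\le\kappa_jR_j$. We claim that the radii of rough pairs are bounded.

If not, then after passing to a subsequence of $(R_j)$ there are rough pairs $(x_j,r_j)$ with $r_j\to\infty$ and $|x_j|+r_j=o(R_j)$. Let $K_j:=\kappa_j^{-1/2}$. As long as there is a rough pair $(x,r)$ with
$$|x-x_j|\le K_jr_j,\qquad 2r_j\le r\le K_jr_j,$$
replace $(x_j,r_j)$ by it. The radii at least double at each step. By induction they stay below $\kappa_jR_j$, and the center moves by at most $2K_j\kappa_jR_j=o(R_j)$ in total. So the process stops.

Let $A$ be a limit of the resulting sets $(E-x_j)/r_j$. It is a minimizer of type (H), and it is $2\delta_0$-flat in all balls of radius at least $3$ centered on its boundary. By Lemma \ref{reif}, Proposition \ref{planelike}, and Lemma \ref{slab}, $A$ is a half-space. This contradicts the roughness of $(x_j,r_j)$, and proves the claim.

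By Lemma \ref{reif}, $E$ is $M$-unlinked for some $M$. By Proposition \ref{planelike} it is plane-like, and in case (H) it is a half-space by Lemma \ref{slab}. \qed

\subsection{Proof of Corollary \ref{genus}}
Assume $0\in\Sigma$. A handle $(\alpha,\beta)$ in $B_R$ of thickness at least $\delta R$ lies in the shell $S:=\{\delta R/2<|x|<R\}$. Since $H_1(S)=0$, the Mayer--Vietoris map
$$H_1(\Sigma\cap S)\to H_1(E\cap S)\oplus H_1(E'\cap S)$$
is onto. Choose cycles $a,b$ which map to $(\alpha,0)$ and $(0,\beta)$. Write $a^-,b^-$ for their pushoffs into $E$, and $a^+,b^+$ for their pushoffs into $E'$. Up to sign, the intersection number of $a$ and $b$ on $\Sigma$ is
$$\lk(a^-,b^+)-\lk(a^+,b^-)=\lk(\alpha,\beta)\neq0.$$
So $\Sigma\cap S$ has positive genus. A large ball $B_R$ contains at least $c\log R$ disjoint shells of this kind. \qed

\subsection{Proof of Corollary \ref{order}}
By Theorem \ref{thmA}, $E$ lies between two half-spaces with the same outer normal $\omega$. Any plane-like minimizer has connected boundary, because by Lemma \ref{components} no component of $E$ or $E'$ fits in a slab.

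Let $k\in\ZZ^3$ with $k\cdot\omega<0$. Put $A:=E\cup(E+k)$ and $V:=(E+k)\setminus E$, so $V$ lies in a slab. Let $\Delta(B)$ be the supremum of the amounts by which $P(A;B)$ can be lowered by a change compactly supported in the ball $B$. Inside $B_\rho$, compare $E$ with a competitor for $A$, and $E+k$ with $E\cap(E+k)$. Adding the two inequalities and using (\ref{submod}), we get for almost every $\rho$
\begin{equation}\label{deficit}
\Delta(B_\rho)\le C\HH^2(V\cap\partial B_\rho).
\end{equation}

On the other hand, there are $L,c>0$ such that $\Delta(B(x,L))\ge c$ for every $x\in V$. If not, a limit of lattice translates is a plane-like minimizer $E_\infty$ such that $E_\infty\cup(E_\infty+k)$ is a minimizer, and some point $x$ lies in $(\overline{E_\infty}+k)\setminus E_\infty$. By the strong maximum principle, the union equals $E_\infty$ or $E_\infty+k$. In the first case the two boundaries touch at $x$, so the sets are equal. Either way $E_\infty\subset E_\infty+k$, which is impossible for a plane-like set when $k\cdot\omega<0$.

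Improvements in disjoint balls add up. So a covering argument and (\ref{deficit}) give
$$|V\cap B_R|\le CR^{-1}|V\cap B_{4R}|$$
for large $R$. Using this three times with $|V\cap B_R|\le CR^2$, we find $|V|=0$. Thus $E+k\subset E$, and the boundaries are disjoint by the strong maximum principle.

If the coordinates of $\omega$ are rationally independent, all the translates of $E$ are strictly ordered. The translates of $\Sigma$ and their limits are then pairwise disjoint minimal surfaces with closed union. They have uniformly bounded second fundamental form by \cite{Sch83}. Any such family, in a manifold of bounded geometry, is the set of leaves of a Lipschitz lamination \cite[Theorem A]{Bac23}. The family is $\ZZ^3$-invariant, so it descends to the torus. \qed

\appendix
\section{Standard facts about minimizers}\label{appendix}
\subsection{Density and compactness}
The facts in this paragraph hold for any integrand of type (P) or (H), with the same proofs as for the euclidean perimeter \cite{Mag12}; see also \cite{CL01,CGN14}. We have
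\begin{equation}\label{submod}
P(A_1\cap A_2;\cdot)+P(A_1\cup A_2;\cdot)\le P(A_1;\cdot)+P(A_2;\cdot).
\end{equation}
Let $E$ minimize in an open set $U$. After a change on a null set, $U$ is the disjoint union of open sets $E,E'$ and their common relative boundary $\Sigma$, and $\HH^2(\Sigma\setminus\partial^*E)=0$. For $x\in\Sigma$ and $B:=B(x,r)\subset U$ we have the \emph{density estimates}
$$|E\cap B|\ge cr^3,\qquad|E'\cap B|\ge cr^3,\qquad\HH^2(\Sigma\cap B)\le Cr^2.$$
Any sequence of minimizing sets has a subsequence which converges to a minimizing set, possibly trivial, and the measures $P$ converge vaguely. By the density estimates, the boundaries converge locally in the Hausdorff sense. So a compact subset of the limit, or of its exterior, eventually lies in the approximating sets, or in their exteriors. In case (P), $\Sigma$ is a smooth minimal surface.

\begin{lemma}\label{components}
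Let $E$ be a minimizer, $U$ an open set, and $V$ a union of components of $E\cap U$. Then $V$ minimizes in $U$, and $P(E;\cdot)=P(V;\cdot)+P(E\setminus V;\cdot)$ in $U$. In particular, $|V\cap B(x,r)|\ge cr^3$ whenever $x\in\overline V$ and $B(x,r)\subset U$.
\end{lemma}
\begin{proof}
Since $U\cap\partial V\subset\Sigma$, the set $V$ has locally finite perimeter in $U$. At $\HH^2$-almost every point of $\Sigma\cap U$, one of $V$ and $E\setminus V$ has density $1/2$ and the other has density $0$. This gives the identity. If $A$ is a competitor for $V$, then $A\cup(E\setminus V)$ is a competitor for $E$, so $P(E)\le P(A)+P(E\setminus V)$.
\end{proof}

\subsection{Homogenization}

\begin{theorem}[\cite{CL01,CT09,CGN14}]\label{homog}
For an integrand of type (P), there are a strictly convex norm $\varphi$ and a constant $M_0$ such that:
\begin{enumerate}
\item If $E_j$ are minimizers, $x_j\in\RR^3$, and $r_j\to\infty$, then a subsequence of $(E_j-x_j)/r_j$ converges to a set which is trivial or a minimizer for $\varphi$. The rescaled measures $P$ converge vaguely.
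\item For each unit vector $\omega$ there is a bounded, periodic, divergence-free field $Z$ with $Z(x)\cdot p\le F(x,p)$ for all $p$, whose mean lies in $\partial\varphi(\omega)$. For each $t$ there is a set $Q$ calibrated by $Z$ (that is, $e_\omega(Q)=0$) with $\{\omega<t\}\subset Q\subset\{\omega<t+M_0\}$.
\end{enumerate}
\end{theorem}

Part (1) is the usual consequence of the $\Gamma$-convergence of the rescaled energies \cite{Ama98,CT09}. Strict convexity and the field $Z$ are in \cite{CGN14}. The sets $Q$ are the sublevel sets of a solution of the cell problem \cite{CT09,CGN14}. Rescalings of $Z$ converge weakly to its mean, so in (1) the rescaled excess converges to the excess of the limit.

\begin{thebibliography}{CGN14}
\bibitem[All74]{All74} W. K. Allard, \emph{A characterization of the area integrand}, Symposia Mathematica XIV, Academic Press, 1974, 429--444.
\bibitem[ASS77]{ASS77} F. J. Almgren, R. Schoen, and L. Simon, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. 139 (1977).
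\bibitem[Ama98]{Ama98} M. Amar, \emph{Two-scale convergence and homogenization on $BV(\Omega)$}, Asymptot. Anal. 16 (1998).
\bibitem[AB06]{AB06} F. Auer and V. Bangert, \emph{Differentiability of the stable norm in codimension one}, Amer. J. Math. 128 (2006), 215--238.
\bibitem[Bac23]{Bac23} A. Backus, \emph{Minimal laminations and level sets of $1$-harmonic functions}, arXiv preprint, 2023.
\bibitem[Ban89]{Ban89} V. Bangert, \emph{On minimal laminations of the torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989), 95--138.
\bibitem[Ber27]{Ber27} S. Bernstein, \emph{\"Uber ein geometrisches Theorem und seine Anwendung auf die partiellen Differentialgleichungen vom elliptischen Typus}, Math. Z. 26 (1927).
\bibitem[CL01]{CL01} L. Caffarelli and R. de la Llave, \emph{Planelike minimizers in periodic media}, Comm. Pure Appl. Math. 54 (2001).
\bibitem[CGN14]{CGN14} A. Chambolle, M. Goldman, and M. Novaga, \emph{Plane-like minimizers and differentiability of the stable norm}, J. Geom. Anal. 24 (2014).
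\bibitem[CT09]{CT09} A. Chambolle and G. Thouroude, \emph{Homogenization of interfacial energies and construction of plane-like minimizers in periodic media through a cell problem}, Netw. Heterog. Media 4 (2009).
\bibitem[DS10]{DS10} D. De Silva and O. Savin, \emph{Minimizers of convex functionals arising in random surfaces}, Duke Math. J. 151 (2010).
\bibitem[Fed69]{Fed69} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem[Goe20]{Goe20} M. Goering, \emph{A geometric proof of regularity of all anisotropic minimal surfaces in $\RR^2$}, arXiv:2007.12953.
\bibitem[Hed32]{Hed32} G. A. Hedlund, \emph{Geodesics on a two-dimensional Riemannian manifold with periodic coefficients}, Ann. of Math. 33 (1932).
\bibitem[Jen61]{Jen61} H. Jenkins, \emph{On two-dimensional variational problems in parametric form}, Arch. Rational Mech. Anal. 8 (1961).
\bibitem[JV07]{JV07} H. Junginger-Gestrich and E. Valdinoci, \emph{Some connections between results and problems of De Giorgi, Moser and Bangert}, arXiv:0707.3327.
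\bibitem[Mag12]{Mag12} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.
\bibitem[Mos86]{Mos86} J. Moser, \emph{Minimal solutions of variational problems on a torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986).
\bibitem[Rad33]{Rad33} T. Rad\'o, \emph{On the Problem of Plateau}, Springer, 1933.
\bibitem[Sch83]{Sch83} R. Schoen, \emph{Estimates for stable minimal surfaces in three dimensional manifolds}, Seminar on Minimal Submanifolds, Ann. of Math. Stud. 103, 1983.
\bibitem[Tay86]{Tay86} J. E. Taylor, \emph{Complete catalog of minimizing embedded crystalline cones}, Proc. Sympos. Pure Math. 44, 1986.
\end{thebibliography}

\end{document}
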